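\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate,geometry,hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\les}{\leqslant}
\newcommand{\gre}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Pl}{\mathcal{P}}
\newcommand{\zz}{\mathfrak{z}}

\title{\Large\textbf{Double-Trace Actions\\ and\\
the Bulk Phase Transition of Adjoint Lattice Gauge Theory}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this paper we study Wilson's lattice gauge theory with the plaquette action
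taken in the adjoint representation. We prove that it has a first-order phase
transition in every dimension $d\gre3$, for the gauge groups $\mathrm{SU}(N)$,
$\mathrm{SO}(N)$ and $\mathrm{Sp}(N)$ with $N$ finite and sufficiently large.
The jump of the mean plaquette is bounded below independently of $N$, and the
transition survives the addition of a small fundamental term. This
establishes, for large $N$, the bulk transition first seen in four-dimensional
simulations in 1981. The action is the quartic spectral action of a finite
Dirac operator, and defines a double-trace matrix model. Its Schwinger-Dyson
equations show that the disordered phase stays locally stable beyond the
critical coupling. Two inequalities for transfer operators show that the
critical coupling strictly decreases with the dimension, and strictly increases
when every second layer of plaquettes is removed. No description of the weakly
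coupled phase is needed.
\end{abstract}

\tableofcontents

\section{Introduction and basics}

In lattice gauge theory \cite{Wilson}, a connection is an assignment of elements
of a compact group $G$ to the links of a lattice. The Wilson action is the sum,
over the plaquettes, of the real part of a character of $G$ evaluated at the
holonomy. The model is well understood at strong coupling \cite{OS}. Its
continuum limit is sought at weak coupling, and a basic question is whether the
two regimes are separated by a singularity of the free energy, called a
\emph{bulk transition}.

For the adjoint character the expected answer has been known for a long time.
Greensite and Lautrup \cite{GL}, and Halliday and Schwimmer \cite{HS}, observed a
first-order transition in simulations of the four-dimensional $\mathrm{SO}(3)$
theory. Bhanot and Creutz \cite{BC} found that it extends to a line in the plane
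of fundamental and adjoint couplings, and Creutz and Moriarty \cite{CM} observed
it for $\mathrm{SU}(N)/\mathbb Z_N$ with larger $N$. At $N=\infty$, it was
explained by Makeenko and Polikarpov \cite{MP}, and by Samuel \cite{Samuel}, on
the basis of factorization. Such an argument does not decide what happens at
finite $N$. In two dimensions, for instance, the same action has a first-order
singularity at $N=\infty$, although its free energy is analytic for every $N$.

The rigorous results on phase transitions concern other models. They include the
deconfinement transition of the $\mathrm U(1)$ theory \cite{Guth,FS}, and
deconfinement on lattices of fixed temporal extent \cite{BS}. First-order
transitions were established by Koteck\'y and Shlosman \cite{KS} for Potts gauge
theories with many states. The closest earlier work is that of van Enter and
Shlosman \cite{vES}. They treat continuous gauge groups in dimension $d\gre3$,
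with the plaquette energy raised to a high power, so that it has a deep and
narrow well and the model resembles a Potts model. They leave the standard
actions open. The more recent work on large $N$ lattice gauge theory, such as
\cite{Chatterjee,SZZ,Lemoine}, is concerned with strong coupling.

Our starting point is an idea from the theory of random finite noncommutative
geometries. Azarfar and Khalkhali \cite{AK} consider a Dirac operator which acts
on $\mathrm M_N(\mathbb C)$ by left and right multiplication, and rewrite its
spectral action as a multi-trace matrix model. They derive the Schwinger-Dyson
equations from the flow of a vector field, and find that, at leading order, the
double-trace terms only shift a single-trace potential by an amount which depends
on the moments. We apply these three steps to a Dirac operator on the lattice,
whose quartic spectral action is the adjoint Wilson action. The topological
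recursion of \cite{AK} is not used.

The result, Theorem \ref{main}, is that \emph{for each $d\gre3$ and each
sufficiently large $N$, the adjoint theory with gauge group $\mathrm{SU}(N)$,
$\mathrm{SO}(N)$ or $\mathrm{Sp}(N)$ has a first-order phase transition}. Here
$N$ is fixed while the volume tends to infinity. The statement is stable under
small changes of the action, and so covers a part of the line of \cite{BC} for
large $N$. To our knowledge, this is the first proof of a first-order bulk
transition, in three or four dimensions, for the Wilson action of a simple Lie
group in an irreducible representation. Our threshold for $N$ is not explicit.
The result does not cover $\mathrm{SO}(3)$, or the fundamental action alone.

The last step of the proof is the contour argument of \cite{KS} (see also
\cite{BK}). In \cite{KS,vES}, its input comes from explicit estimates on both
phases. In our case, the second phase is a non-abelian gauge theory at a finite
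't~Hooft coupling, for which we have no such estimates. We compare the model with
itself instead. Sections \ref{sec-SDE} and \ref{sec-single} exclude plaquettes
with small but nonzero normalized trace. Sections \ref{sec-critical} and
\ref{sec-transfer} show that a disordered layer forces disorder on its neighbors.
The latter is a strict inequality between critical couplings, in the spirit of
\cite{AG}.

In the following, we recall the definition of the model. Let
$\Lambda=(\mathbb Z/L\mathbb Z)^d$, with $L\gre6$ even. A configuration assigns
$U_{xy}=U_{yx}^{-1}\in G$ to each link, and $\di U$ denotes the product of the
normalized Haar measures. The set $\Pl$ of plaquettes has $m|\Lambda|$ elements,
where $m=d(d-1)/2$. We choose an orientation and a base point for each $p\in\Pl$,
and denote its holonomy by $U_p$. The group $G$ is one of the following groups of
$N\times N$ matrices, with $N\gre4$, and $\chi$ is the character of its adjoint
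representation:\footnote{Thus $\mathrm{Sp}(N)$ is the compact symplectic group,
and is defined for even $N$.}
\begin{equation}\label{table}
\begin{array}{c|cccc}
G&\mathrm U(N)&\mathrm{SU}(N)&\mathrm{SO}(N)&\mathrm{Sp}(N)\\ \hline
\chi(g)&|\Tr g|^2&|\Tr g|^2-1&\frac12\big((\Tr g)^2-\Tr g^2\big)
&\frac12\big((\Tr g)^2+\Tr g^2\big)\\[0.2em]
\theta&1&1&1/2&1/2
\end{array}
\end{equation}
Note that $\dim G=\theta N^2+O(N)$. We write $\tr=N^{-1}\Tr$.

\begin{definition}
A \emph{perturbation} is a continuous real class function $w$ on $G$ such that
$w(g^{-1})=w(g)$. The adjoint theory with coupling $\beta$ and perturbation $w$
is the probability measure
\begin{equation}\label{model}
\di\Prob=\frac1{Z_\Lambda}\exp\Big(\sum_{p\in\Pl}
\big[\beta\chi(U_p)+N^2w(U_p)\big]\Big)\di U\,.
\end{equation}
Its \emph{free energy} and \emph{mean plaquette} are\footnote{The limit exists
by the usual argument: deleting the plaquettes which do not lie in one of a
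family of disjoint boxes of side $\ell$ changes $\log Z_\Lambda$ by a fraction
$O(1/\ell)$ of the volume. This also shows that the other large quotients of
$\mathbb Z^d$ which occur below give the same limit.}
\begin{equation}
\psi(\beta)=\lim_{L\to\infty}\frac{\log Z_\Lambda}{\theta N^2|\Pl|}\,,
\qquad
\bar u=\frac1{\theta N^2|\Pl|}\sum_{p\in\Pl}\chi(U_p)\,.
\end{equation}
A \emph{first-order transition} is a point where $\psi$ is not differentiable.
\end{definition}

The function $\psi$ is convex, and the limit points of $\E[\bar u]$ as
$L\to\infty$ lie between its one-sided derivatives $\psi'_-(\beta)$ and
$\psi'_+(\beta)$. If these are equal, then $\bar u\to\psi'(\beta)$ in probability,
by the exponential Chebyshev inequality.

\section{Double-trace form of the action}

Consider the Hilbert space $\ell^2(\Lambda)\otimes\mathrm M_N(\mathbb C)$, and the
self-adjoint operator
\begin{equation}
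(DB)_x=\sum_{y\sim x}U_{xy}\,B_y\,U_{xy}^{*}\,,
\end{equation}
which is a Dirac operator of the kind attached to gauge networks in \cite{MvS}.
A closed walk with holonomy $g$ contributes $\Tr(g\otimes\bar g)=|\Tr g|^2$ to the
trace of a power of $D$. Hence
\begin{equation}
\Tr(D^4)=\text{const}+8N^2\sum_{p\in\Pl}v_p\,,\qquad
v_p\coloneqq|\tr U_p|^2\in[0,1]\,.
\end{equation}
By \eqref{table}, we have
\begin{equation}\label{chi-v}
\big|\chi(U_p)-\theta N^2v_p\big|\les N\,.
\end{equation}
Thus, up to terms of lower order and the perturbation, the density in
\eqref{model} is proportional to the double-trace weight
\begin{equation}
W_\beta=\exp\Big(\theta N^2\beta\sum_{p\in\Pl}v_p\Big)\gre1\,,\qquad\beta\gre0\,.
\end{equation}

The joint law of the $v_p$ under Haar measure is the same for $\mathrm{SU}(N)$ and
$\mathrm U(N)$, since they do not change when a link variable is multiplied by a
phase. Up to the end of Section \ref{sec-transfer}, we therefore take $G$ to be
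$\mathrm U(N)$, $\mathrm{SO}(N)$ or $\mathrm{Sp}(N)$. The traces take values in
$\mathbb K=\mathbb C$ in the first case, and in $\mathbb K=\mathbb R$ in the other
two.

Let $k_b(g)=\exp(\theta b\,|\Tr g|^2)$, $b\gre0$, be the weight of one plaquette.
Convolution with $k_b$ acts on the $\pi$-isotypic component of $L^2(G)$ by a scalar
$\hat k_b(\pi)$.

\begin{lemma}\label{kernel}
For $0\les b<1$, we have $\int_Gk_b\les2/(1-b)$. If $b\gre0$, $0\les b'<1$ and
$\gamma^2=bb'$, $\gamma\gre0$, then, for every irreducible representation $\pi$,
\begin{equation}\label{decimation}
\hat k_b(\pi)\gre0\,,\qquad
\hat k_\gamma(\pi)^2\les\frac2{1-b'}\,\hat k_b(\pi)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $n_j(\pi)$ be the multiplicity of $\pi$ in
$(\mathbb C^N\otimes\overline{\mathbb C^N})^{\otimes j}$, whose character is
$|\Tr g|^{2j}$. Then
\begin{equation}\label{fourier}
\hat k_b(\pi)=\frac1{\dim\pi}\sum_{j\gre0}\frac{(\theta b)^j}{j!}\,n_j(\pi)\gre0\,.
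\end{equation}
By the first fundamental theorem of invariant theory \cite{Weyl}, the invariant
tensors are spanned by $j!$ permutations for $\mathrm U(N)$, and by $(2j-1)!!$
pairings for $\mathrm O(N)$ and $\mathrm{Sp}(N)$. Summing the series for the
trivial representation, we get $\int k_b\les(1-b)^{-1}$ in the first case, and
$\int k_b\les(1-b)^{-1/2}$ in the others. Passing from $\mathrm O(N)$ to
$\mathrm{SO}(N)$ costs at most a factor $2$. Finally, the Cauchy-Schwarz
inequality in \eqref{fourier} gives
$\hat k_\gamma(\pi)^2\les\hat k_b(\pi)\hat k_{b'}(\pi)$, and
$\hat k_{b'}(\pi)\les\int k_{b'}$ because $k_{b'}$ is positive.
\end{proof}

\section{Schwinger-Dyson equations}\label{sec-SDE}

When its traces are frozen, the double-trace action becomes a single-trace action
with one coupling for each plaquette. For $\sigma\in\mathbb K^{\Pl}$ with
$|\sigma_p|\les1$, let
\begin{equation}
S_\sigma=2\theta N\sum_{p\in\Pl}\re\big(\sigma_p\Tr U_p\big)\,,\qquad
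Y(\sigma)=\int e^{S_\sigma}\di U\,.
\end{equation}
We denote by $\E_\sigma$ the expectation with respect to
$e^{S_\sigma}\di U/Y(\sigma)$, and by $\|\cdot\|$ the corresponding $L^2$-norm. We
need the loop equations of this model (cf. \cite{MM,Chatterjee}) in mean square.

Fix an oriented link $e$. For each of the $2(d-1)$ plaquettes $q\ni e$, we may
choose the orientation and base point so that $U_q=U_eB_q$, where $B_q$ does not
involve $e$.\footnote{Reversing the orientation of $q$ and replacing $\sigma_q$ by
$\bar\sigma_q$ leaves $S_\sigma$ unchanged.} Consider a word
\begin{equation}
A=U_eB_1\,U_eB_2\cdots U_eB_k\,,\qquad k\gre1\,,
\end{equation}
where the $B_j$ are words in the other link variables and their inverses. Let
$A_j=U_eB_1\cdots U_eB_j$, with $A_0=1$, and let $A_j'=A_j^{-1}A$. Put
\begin{equation}\label{residual}
R(A)=\sum_{j=0}^{k-1}\tr A_j\,\tr A_j'
+\sum_{q\ni e}\Big(\sigma_q\tr(AU_q)-\bar\sigma_q\tr(AU_q^{-1})\Big)\,.
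\end{equation}

\begin{proposition}\label{SDE}
We have $\|R(A)\|^2\les C/N$, where $C$ depends only on $k$ and $d$.
\end{proposition}

\begin{proof}
Let $(X_a)$ be an orthonormal basis of the Lie algebra of $G$ for the inner product
$-\Tr(XX')$. For $g\in G$, we have the standard contraction formulas
\begin{equation}\label{contraction}
\sum_aX_a\,g\,X_a=-\theta\big(\Tr g\cdot1+\kappa\,g^{-1}\big)\,,\qquad
\sum_a\Tr(X_ag)\,X_a=-\theta\big(g-|\kappa|\,g^{-1}\big)\,,
\end{equation}
where $\kappa=0,-1,1$ for $\mathrm U(N)$, $\mathrm{SO}(N)$, $\mathrm{Sp}(N)$,
respectively. Let $\partial_a$ be the vector field with the flow
$U_e\mapsto e^{tX_a}U_e$. This flow preserves $\di U$. Hence, for every smooth
function $H$,
\begin{equation}\label{flow}
\sum_a\int\partial_a\Big(H\,\Tr(X_aA)\,e^{S_\sigma}\Big)\di U=0\,.
\end{equation}
Since $\partial_aA=\sum_{j<k}A_jX_aA_j'$, the first formula in \eqref{contraction}
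gives
\begin{equation}
\Big|\sum_a\partial_a\Tr(X_aA)+\theta N^2\sum_{j=0}^{k-1}\tr A_j\,\tr A_j'\Big|
\les kN\,.
\end{equation}
We have $\partial_aS_\sigma=\theta N\sum_{q\ni e}
\big(\sigma_q\Tr(X_aU_q)-\bar\sigma_q\Tr(X_aU_q^{-1})\big)$. If $\kappa\neq0$, then
$\sigma_q$ is real and $2\theta=1$. So, in all three cases, the second formula gives
\begin{equation}
\sum_a(\partial_aS_\sigma)X_a
=-\theta N\sum_{q\ni e}\big(\sigma_qU_q-\bar\sigma_qU_q^{-1}\big)\,.
\end{equation}
By substituting these into \eqref{flow}, we get
\begin{equation}\label{tested}
\theta N^2\,\big|\E_\sigma[H\,R(A)]\big|
\les kN\sup|H|+\sup\Big|\sum_a\Tr(X_aA)\,\partial_aH\Big|\,.
\end{equation}
Take $H=\overline{R(A)}$. Then $|H|\les k+4(d-1)$. By Bessel's inequality,
$\sum_a|\Tr(X_ag)|^2\les N$ for every unitary $g$. Each trace in $H$ is normalized
and contains $U_e^{\pm1}$ at most $k+1$ times, so that
$\sum_a|\partial_aH|^2\les C/N$. By the Cauchy-Schwarz inequality, the last term of
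\eqref{tested} is bounded by a constant.
\end{proof}

\section{The corresponding single-trace model}\label{sec-single}

\subsection{One plaquette}

Let $\nu_b$ be the probability measure on $G$ with density proportional to
$\exp(2\theta Nb\re\Tr g)$. It is invariant under conjugation and inversion. By
Schur's lemma, $\int g\,\di\nu_b=m_N(b)\cdot1$ with $m_N(b)$ real. The following
lemma is a part of the solution of Gross and Witten \cite{GW}. We include a proof
which covers the three families of groups.

\begin{lemma}\label{one-plaquette}
Let $0\les b\les1/12$. As $N\to\infty$, we have $m_N(b)\to b$, and the relative
entropy of $\nu_b$ with respect to Haar measure is $\theta N^2(b^2+o(1))$.
\end{lemma}

\begin{proof}
Take $\sigma_p=b$ for one plaquette $p$, and $\sigma_q=0$ otherwise. Then $U_p$ has
the law $\nu_b$. With $t_k=\tr U_p^k$, Equation \eqref{residual} reads
\begin{equation}
R(U_p^k)=t_k+\sum_{j=1}^{k-1}t_jt_{k-j}+b\,(t_{k+1}-t_{k-1})\,,\qquad k\gre1\,.
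\end{equation}
The right-hand side vanishes for the sequence $\tau_0=1$, $\tau_1=b$, and $\tau_k=0$
for $k\gre2$. Let $y_k=\limsup_N\|t_k-\tau_k\|$, so that $y_0=0$ and $y_k\les2$.
Subtracting the two equations, and using Proposition \ref{SDE} and
$|t_j|,|\tau_j|\les1$, we get
\begin{equation}
y_k\les2\sum_{j=1}^{k-1}y_j+b\,(y_{k+1}+y_{k-1})\,.
\end{equation}
Thus $y=\sum_{k\gre1}5^{-k}y_k$ satisfies $y\les(\frac12+\frac{26}5b)\,y$. The factor
is less than one, so $y=0$ and $m_N(b)\to b$. The logarithm of the normalizing
constant of $\nu_b$ is $2\theta N^2\int_0^bm_N(t)\di t$. Hence the entropy equals
$2\theta N^2\big(b\,m_N(b)-\int_0^bm_N(t)\di t\big)$, and dominated convergence
finishes the proof.
\end{proof}

\subsection{Local stability of the disordered phase}

In this subsection $C$ denotes constants which depend only on $d$.

\begin{lemma}\label{single-bound}
If $|\sigma_p|\les s\les1$ for all $p$, then
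\begin{equation}
\log Y(\sigma)\les\theta N^2\Big[\big(1+96(d-1)^2s\big)\sum_{p}|\sigma_p|^2
+CN^{-1/2}|\Lambda|\Big]\,.
\end{equation}
\end{lemma}

\begin{proof}
The second sum in \eqref{residual} is at most $4(d-1)s$ in absolute value.
Proposition \ref{SDE}, first with $k=1$ and then with $k=2$, gives
\begin{align}
\|\tr(U_eB_1)\|&\les4(d-1)s+CN^{-1/2}\,,\label{once}\\
\|\tr(U_eB_1U_eB_2)\|&\les8(d-1)s+CN^{-1/2}\,.\label{twice}
\end{align}
For each plaquette $p$, choose a link $e=e(p)$ of $p$, and consider $R(U_p)$. It
contains the terms $\tr U_p-\bar\sigma_p$. The traces $\tr(U_pU_q)$, $q\ni e$, are of
the form \eqref{twice}. For $q\neq p$, the plaquettes $p$ and $q$ share only the link
$e$. Hence $U_pU_q^{-1}$ contains another link of $p$ exactly once, and \eqref{once}
applies with that link. Therefore
\begin{equation}
\big|\E_\sigma[\tr U_p]-\bar\sigma_p\big|
\les12(d-1)s\sum_{q\ni e(p)}|\sigma_q|+CN^{-1/2}\,.
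\end{equation}
In addition,
\begin{equation}
\sum_p|\sigma_p|\sum_{q\ni e(p)}|\sigma_q|
\les\sum_e\Big(\sum_{q\ni e}|\sigma_q|\Big)^2\les8(d-1)\sum_p|\sigma_p|^2\,.
\end{equation}
We apply these bounds to $t\sigma$, $0\les t\les1$, and get
\begin{align}
\frac{\di}{\di t}\log Y(t\sigma)
&=2\theta N^2\re\sum_p\sigma_p\,\E_{t\sigma}[\tr U_p]\nonumber\\
&\les2\theta N^2\Big[t\big(1+96(d-1)^2s\big)\sum_p|\sigma_p|^2
+CN^{-1/2}|\Lambda|\Big]\,.
\end{align}
Since $Y(0)=1$, the lemma follows by integration.
\end{proof}

We now return to the double-trace weight. Fix $0<\gamma<1$, and choose
$0<\delta<1$ such that
\begin{equation}\label{delta}
1+96(d-1)^2\sqrt\delta\les1/\gamma\,.
\end{equation}
Let $\mathcal N$ be a $(1/N)$-net of $\{\sigma\in\mathbb K:|\sigma|\les\sqrt\delta\}$
with at most $CN^2$ elements. From the identity
\begin{equation}
\gamma|z|^2=2\re(\sigma z)-\frac{|\sigma|^2}\gamma
+\frac{|\sigma-\gamma\bar z|^2}\gamma\,,
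\end{equation}
we see that, for $z\in\mathbb K$ with $|z|^2\les\delta$,
\begin{equation}
e^{\theta N^2\gamma|z|^2}\les e^{1/\gamma}\sum_{\sigma\in\mathcal N}
\exp\Big(\theta N^2\Big[2\re(\sigma z)-\frac{|\sigma|^2}\gamma\Big]\Big)\,.
\end{equation}
Taking $z=\tr U_p$ at every plaquette, we get
\begin{equation}
\int_{\{\max_pv_p\les\delta\}}W_\gamma\di U
\les\big(Ce^{1/\gamma}N^2\big)^{|\Pl|}\max_{\sigma\in\mathcal N^{\Pl}}
Y(\sigma)\exp\Big(-\frac{\theta N^2}\gamma\sum_p|\sigma_p|^2\Big)\,.
\end{equation}
By Lemma \ref{single-bound} and \eqref{delta}, the maximum is at most
$\exp(CN^{3/2}|\Lambda|)$. Thus we have shown:

\begin{proposition}\label{barrier}
For each $0<\gamma<1$ there is $0<\delta<1$, depending only on $d$ and $\gamma$, such
that
\begin{equation}
\limsup_{N\to\infty}\ \sup_L\ \frac1{N^2|\Lambda|}
\log\int_{\{\max_pv_p\les\delta\}}W_\gamma\di U\les0\,.
\end{equation}
\end{proposition}

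\section{Large-\texorpdfstring{$N$}{N} critical couplings}\label{sec-critical}

We will compare models of different dimensions $2\les k\les d$. A plaquette of the
$k$-dimensional torus is called \emph{vertical} if it contains the $k$-th direction,
and \emph{horizontal} otherwise. For $a,b\gre0$, let
\begin{equation}
F_{k,N}(a,b)=\lim_{L\to\infty}\frac1{\theta N^2L^k}\log\int
\exp\Big(\theta N^2\Big[a\sum_{p\text{ horizontal}}v_p
+b\sum_{p\text{ vertical}}v_p\Big]\Big)\di U\,.
\end{equation}
These functions vanish at the origin, and are convex, nondecreasing in each variable,
and Lipschitz uniformly in $N$. By the Arzel\`a-Ascoli theorem, every sequence of
groups with $N\to\infty$ has a subsequence, within one family, along which
\begin{equation}\label{subsequence}
F_{k,N}\longrightarrow F_k\qquad\text{locally uniformly, for }2\les k\les d\,.
\end{equation}
We fix such a subsequence, and take all limits in $N$ along it. The choice is removed
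in Section \ref{sec-main}. We write $F_k(\beta)=F_k(\beta,\beta)$. The limits satisfy
\begin{align}
F_k(a,0)&=F_{k-1}(a)&&(k\gre3)\,,\label{layers}\\
F_k(0,b)&=0&&(0\les b\les1)\,,\label{axial}\\
F_k\Big(\frac{(k-2)a+2b}k\Big)&\les F_k(a,b)\,.\label{average}
\end{align}
Indeed, the horizontal layers are independent when $b=0$. For \eqref{axial}, delete
one layer of vertical plaquettes, which does not change the limit in $L$, and
integrate over the horizontal links one layer at a time. Each remaining vertical
plaquette gives a factor $\int k_b$, which is bounded in $N$ for $b<1$ by Lemma
\ref{kernel}. The case $b=1$ follows by continuity. For \eqref{average}, average the
couplings over the $k$ choices of the vertical direction, and use H\"older's
inequality.

By \eqref{axial}, we have $F_2(\beta)=0$ for $\beta\les1$. We define the
\emph{critical couplings} by
\begin{equation}
\beta_2=1\,,\qquad\beta_k=\sup\{\beta\gre0:F_k(\beta)=0\}\quad(k\gre3)\,.
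\end{equation}

\begin{lemma}\label{cube}
Let $\beta^*=5/(5+12^{-8})$. For $3\les k\les d$, we have
\begin{equation}
2/k\les\beta_k\les\beta_{k-1}\,,\qquad\beta_k\les\beta^*<1\,.
\end{equation}
\end{lemma}

\begin{proof}
The lower bound follows from \eqref{axial} and \eqref{average}. By \eqref{layers}, we
have $F_k(\beta)\gre F_{k-1}(\beta)$. So it suffices to show that
$\beta_3\les\beta^*$.

The three-dimensional torus contains $L^3/8$ disjoint unit cubes. We discard the other
plaquettes, whose weights are at least one. The fundamental group of the edge graph of
a cube is free of rank five. It has a basis of loops, conjugate to the boundaries of
five faces, whose product is conjugate to the boundary of the sixth. The holonomies of
a free basis are independent and Haar distributed. Hence each cube contributes
\begin{equation}
Z_{\mathrm{cube}}=\int_{G^5}k_\beta(g_1g_2\cdots g_5)\prod_{i=1}^5k_\beta(g_i)\di g_i\,.
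\end{equation}
We apply the Gibbs variational inequality with the trial measure $\nu_b^{\otimes5}$,
$b=1/12$. Under this measure, $\tr g_i$ has mean $m_N(b)$, and $\tr(g_1\cdots g_5)$ has
mean $m_N(b)^5$. By Jensen's inequality and Lemma \ref{one-plaquette},
\begin{equation}
8F_3(\beta)\gre\liminf_N\frac{\log Z_{\mathrm{cube}}}{\theta N^2}
\gre\beta\,(5b^2+b^{10})-5b^2\,,
\end{equation}
which is positive for $\beta>\beta^*$.
\end{proof}

In particular, $F_k(\beta_k)=0$ for all $k\gre2$, by continuity.

\section{Transfer operators}\label{sec-transfer}

Let $\mathcal X$ be the space of configurations on a torus $T$ of side $L$ and dimension
at least two. Denote by $V_a$ the weight $W_a$ of $T$, regarded also as a multiplication
operator on $L^2(\mathcal X)$. Two adjacent copies of $T$ are joined by links $g_x$,
$x\in T$. Integration over these links gives the symmetric kernel
\begin{equation}
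K_b(U,U')=\int\prod_{\{x,y\}}k_b\big(U_{xy}\,g_y\,(U'_{xy})^{-1}g_x^{-1}\big)
\prod_{x\in T}\di g_x\,,
\end{equation}
where the first product runs over the links of $T$. For a finite graph $\Gamma$, let
\begin{equation}
Z(\Gamma;a,b)=\int_{\mathcal X^\Gamma}\prod_{i\in\Gamma}V_a(U^i)
\prod_{i\sim j}K_b(U^i,U^j)\prod_{i\in\Gamma}\di U^i\,,
\end{equation}
with one factor $K_b$ for each edge. If $\Gamma$ is the cycle $C_n$, this is the
partition function on $T\times C_n$ with horizontal coupling $a$ and vertical coupling
$b$, and it equals $\Tr\,(V_a^{1/2}K_bV_a^{1/2})^n$.

\subsection{Dependence on the dimension}

The next lemma is a form of Sidorenko's inequality for grids \cite{Sidorenko}, adapted
to vertex weights.

\begin{lemma}\label{dimension}
For $4\les k\les d$ and $\beta,\beta'\gre0$, we have
\begin{equation}
F_k(\beta)+F_{k-2}(\beta')\gre2\,F_{k-1}\Big(\frac{\beta+\beta'}2,\beta\Big)\,.
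\end{equation}
\end{lemma}

\begin{proof}
Let $T$ have dimension $k-2$. Let $\Gamma$ be the graph whose vertices are the pairs
$(i,j)\in(\mathbb Z/2L\mathbb Z)^2$ with $i+j$ even, and in which $(i,j)$ is adjacent to
the four points $(i\pm1,j\pm1)$. It is a quotient of the square lattice, turned by
$45^\circ$, with $2L^2$ vertices. Then $Z(\Gamma;\beta,\beta)$ is the partition function
on the $k$-dimensional lattice $\Gamma\times T$, with the plaquettes parallel to $\Gamma$
omitted. Since the omitted weights are at least one,
\begin{equation}\label{omit}
\limsup_{L\to\infty}\frac{\log Z(\Gamma;\beta,\beta)}{\theta N^2\cdot2L^k}
\les F_{k,N}(\beta,\beta)\,.
\end{equation}
Each row of $\Gamma$ has $L$ vertices, and two consecutive rows form a zigzag cycle of
length $2L$. Consider the operator on $L^2(\mathcal X^L)$ with the kernel
\begin{equation}
\mathcal S(\mathbf x,\mathbf y)=\prod_{i\in\mathbb Z/L\mathbb Z}
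V_\beta(x_i)^{1/2}\,K_\beta(x_i,y_i)\,K_\beta(y_i,x_{i+1})\,V_\beta(y_i)^{1/2}\,.
\end{equation}
We have
$Z(\Gamma;\beta,\beta)=\Tr\,(\mathcal S\mathcal S^*)^L\gre\|\mathcal S\|_{\mathrm{op}}^{2L}$.
Let $z=\int_{\mathcal X}V_{\beta'}$, and consider the unit vector
$f=\big((V_{\beta'}/z)^{1/2}\big)^{\otimes L}$. Since
$(V_\beta V_{\beta'})^{1/2}=V_{(\beta+\beta')/2}$, we get
\begin{equation}
\|\mathcal S\|_{\mathrm{op}}\gre\langle f,\mathcal Sf\rangle
=z^{-L}\,Z\Big(C_{2L};\frac{\beta+\beta'}2,\beta\Big)\,.
\end{equation}
Therefore
\begin{equation}
\frac{\log Z(\Gamma;\beta,\beta)}{2L^k}\gre
2\cdot\frac{\log Z\big(C_{2L};\frac{\beta+\beta'}2,\beta\big)}{2L^{k-1}}
-\frac{\log z}{L^{k-2}}\,.
\end{equation}
We divide by $\theta N^2$, let $L\to\infty$ using \eqref{omit}, and then let
$N\to\infty$.
\end{proof}

\begin{proposition}\label{strict}
The critical couplings satisfy $\beta_d<\beta_{d-1}<\cdots<\beta_2=1$.
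\end{proposition}

\begin{proof}
Lemma \ref{cube} gives $\beta_3<\beta_2$. Let $k\gre4$, and suppose that
$\beta_{k-1}<\beta_{k-2}$. Take $\beta=\beta_k$ and $\beta'=\beta_{k-2}$ in Lemma
\ref{dimension}. The left-hand side vanishes, so $F_{k-1}(a,\beta_k)=0$ for
$a=(\beta_k+\beta_{k-2})/2$. We have $a>\beta_k$, because
$\beta_k\les\beta_{k-1}<\beta_{k-2}$. By \eqref{average},
\begin{equation}
\beta_{k-1}\gre\frac{(k-3)a+2\beta_k}{k-1}>\beta_k\,.\qedhere
\end{equation}
\end{proof}

\subsection{The diluted model}

Let $\widetilde W_\gamma$ be the weight on $\Lambda$ obtained from $W_\gamma$ by omitting
all horizontal plaquettes in the layers where the coordinate $x_d$ is even.

\begin{proposition}\label{diluted}
There exists $\gamma>\beta_d$ such that
\begin{equation}\label{diluted-eq}
\limsup_{N\to\infty}\ \limsup_{L\to\infty}\ \frac1{N^2|\Lambda|}
\log\int\widetilde W_\gamma\di U\les0\,.
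\end{equation}
The same then holds for all smaller $\gamma\gre0$.
\end{proposition}

\begin{proof}
Let $T$ have dimension $d-1$, and let $n=(d-1)L^{d-1}$ be its number of links. We have
$K_b=\mathcal C_b\Pi$, where $\mathcal C_b$ is the convolution with $k_b$ in each link
variable, and $\Pi$ is the orthogonal projection onto the gauge invariant functions. The
operators $\mathcal C_b$ are scalar on the isotypic components of $L^2(G^n)$, and they
commute with $\Pi$ because $k_b$ is a class function.

Fix $b'\in(\beta_d,1)$, and put $b=\gamma^2/b'$. By \eqref{decimation}, we have the
operator inequality
\begin{equation}
0\les K_\gamma^2\les\Big(\frac2{1-b'}\Big)^nK_b\,.
\end{equation}
It is preserved under multiplication by $V_\gamma^{1/2}$ on both sides. By the min-max
principle, it then passes to the eigenvalues, and
\begin{equation}
\int\widetilde W_\gamma\di U=\Tr\big(V_\gamma^{1/2}K_\gamma^2V_\gamma^{1/2}\big)^{L/2}
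\les\Big(\frac2{1-b'}\Big)^{nL/2}Z(C_{L/2};\gamma,b)\,.
\end{equation}
The prefactor is independent of $N$. Hence \eqref{diluted-eq} holds as soon as
$F_d(\gamma,\gamma^2/b')=0$.

The nonnegative convex function $F_d$ vanishes at $(\beta_d,\beta_d)$, and, by
\eqref{layers}, at $(\beta_{d-1},0)$. So it vanishes on the segment between these points.
Since $\beta_{d-1}>\beta_d$ by Proposition \ref{strict}, and $\beta_d^2/b'<\beta_d$, the
segment contains a point $(a_1,b_1)$ with $a_1>\beta_d$ and $b_1>\beta_d^2/b'$. For
$\gamma>\beta_d$ close enough to $\beta_d$, we have $\gamma\les a_1$ and
$\gamma^2/b'\les b_1$. By monotonicity, $F_d(\gamma,\gamma^2/b')=0$.
\end{proof}

\section{Chessboard estimates}

We return to the measure \eqref{model}, and allow $G=\mathrm{SU}(N)$ again. Along the
sequence \eqref{subsequence}, we consider perturbations $w=w_N$ with $\sup|w_N|\to0$.

The \emph{blocks} are the unit cubes $B_x=x+\{0,1\}^d$, $x\in\Lambda$. Each block has $2d$
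facets, and contains $M=2^{d-2}m$ plaquettes. The reflection $x_i\mapsto2j-x_i$,
$j\in\mathbb Z$, fixes two hyperplanes of $\Lambda$, and each plaquette lies in one of the
two closed halves which they bound. The plaquette weight is invariant under conjugation
and inversion. Therefore, given the links in the two hyperplanes, the two halves are
independent, and their laws are exchanged by the reflection. This means that $\Prob$ is
\emph{reflection positive}.

Let $\mathcal A$ be an event which depends on the links of $B_0$. Denote by
$\vartheta_x\mathcal A$ its image in $B_x$ under successive reflections, and put
\begin{equation}
\mathcal A^\Lambda=\bigcap_{x\in\Lambda}\vartheta_x\mathcal A\,,\qquad
\zz(\mathcal A)=\Prob(\mathcal A^\Lambda)^{1/|\Lambda|}\,.
\end{equation}
Reflection positivity implies the \emph{chessboard estimate} (see \cite{FILS}, and
\cite{Biskup}, Section 5): for distinct $x_1,\dots,x_n\in\Lambda$,
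\begin{equation}\label{chessboard}
\Prob\Big(\bigcap_{j=1}^n\vartheta_{x_j}\mathcal A_j\Big)\les\prod_{j=1}^n\zz(\mathcal A_j)\,,
\qquad\text{and}\qquad
\zz\Big(\bigcup_j\mathcal A_j\Big)\les\sum_j\zz(\mathcal A_j)\,.
\end{equation}
By \eqref{chi-v}, for $0\les\beta\les1$ we have
\begin{equation}\label{compare}
\zz(\mathcal A)\les e^{2m(N+N^2\sup|w|)}
\bigg(\frac{\int_{\mathcal A^\Lambda}W_\beta\di U}{\int W_\beta\di U}\bigg)^{1/|\Lambda|}\,.
\end{equation}
The first factor is $e^{o(N^2)}$, and the denominator is at least one. All our events
depend only on the $v_p$, so for $\mathrm{SU}(N)$ the ratio can be computed with
$\mathrm U(N)$.

We choose the constants in the following order. Let $\gamma_0=(1+\beta^*)/2$, let $\delta$
be given by Proposition \ref{barrier} for $\gamma_0$, and put
\begin{equation}\label{c}
c=\delta/(2M)\,.
\end{equation}
\emph{These three numbers depend only on $d$.} Let $0<\eta<c$ be given. Take
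$\gamma\in(\beta_d,\gamma_0]$ as in Proposition \ref{diluted}, and let $\beta_-=1/d$ and
$\beta_+=(\beta_d+\gamma)/2$. Then $\beta_-<\beta_d<\beta_+<\gamma<1$, and
$F_d(\beta_+)>0$. Finally, choose $\xi>0$ such that
\begin{equation}\label{xi}
\xi<\eta/2\,,\qquad m\xi<2^{2-d}(\gamma-\beta_+)\,\delta\,,\qquad m\xi<F_d(\beta_+)\,.
\end{equation}

A block or a facet is called \emph{disordered} if $v_p\les\xi$ for all of its plaquettes.
Consider the following events, each of which is invariant under the symmetries of $B_0$:
\begin{itemize}
\item $\mathcal D$: the block $B_0$ is disordered;
\item $\mathcal M$: the largest $v_p$ in $B_0$ belongs to $(\xi,\delta]$;
\item $\mathcal I$: the block $B_0$ is not disordered, but one of its facets is.
\end{itemize}

\begin{proposition}\label{suppressed}
Let $L\to\infty$ and then $N\to\infty$. In the sense of upper limits:
\begin{enumerate}[(i)]
\item $\zz(\mathcal M)\to0$ and $\zz(\mathcal I)\to0$, uniformly in $\beta\in[0,\beta_+]$;
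\item $\zz(\mathcal D^c)\to0$ at $\beta=\beta_-$;
\item $\zz(\mathcal D)\to0$ at $\beta=\beta_+$.
\end{enumerate}
\end{proposition}

\begin{proof}
A plaquette of $B_0$ has $2^{2-d}|\Lambda|$ images under the reflections. They are the
plaquettes parallel to it whose $d-2$ transverse coordinates have the same parities. By
\eqref{chessboard}, we may split each event into a bounded number of pieces. For each piece
we show that the ratio in \eqref{compare} is exponentially small in $N^2|\Lambda|$.

The event $\mathcal M$ is the union, over the plaquettes $p$ of $B_0$, of the events
$\mathcal A=\mathcal M\cap\{v_p>\xi\}$. On $\mathcal A^\Lambda$, we have $v_q\les\delta$ for
all $q\in\Pl$, and, for $\beta\les\beta_+$,
\begin{equation}
W_\beta\les W_{\gamma_0}\exp\big(-\theta N^2\,2^{2-d}(\gamma_0-\beta_+)\,\xi\,|\Lambda|\big)\,.
\end{equation}
Proposition \ref{barrier} gives $\zz(\mathcal M)\to0$.

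On $\mathcal I\setminus\mathcal M$, some facet is disordered, and $v_p>\delta$ for some
plaquette $p$ of $B_0$, which cannot lie in that facet. Let $\mathcal A$ be this event for a
given facet and a given $p$. By the symmetries of the lattice, we may assume that the facet
is $\{x_d=0\}$. On $\mathcal A^\Lambda$, every plaquette omitted from $\widetilde W_\gamma$
has $v_q\les\xi$, whereas all images of $p$ are present in $\widetilde W_\gamma$. Hence, for
$\beta\les\beta_+$,
\begin{equation}
W_\beta\les\widetilde W_\gamma
\exp\Big(\theta N^2\big[m\xi-2^{2-d}(\gamma-\beta_+)\,\delta\big]\,|\Lambda|\Big)\,.
\end{equation}
The bracket is negative by \eqref{xi}, and Proposition \ref{diluted} completes the proof of
(i).

The event $\mathcal D^c$ is the union of the events $\mathcal A=\{v_p>\xi\}$. On
$\mathcal A^\Lambda$,
\begin{equation}
W_{\beta_-}\les W_{\beta_d}\exp\big(-\theta N^2\,2^{2-d}(\beta_d-\beta_-)\,\xi\,|\Lambda|\big)\,,
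\end{equation}
and (ii) follows from $F_d(\beta_d)=0$. On $\mathcal D^\Lambda$, we have
$W_{\beta_+}\les\exp(\theta N^2m\xi|\Lambda|)$. The denominator in \eqref{compare} grows at
the rate $F_d(\beta_+)>m\xi$, and this gives (iii).
\end{proof}

\begin{lemma}\label{Peierls}
Let $\rho$ be the fraction of the blocks which are not disordered. If $\zz(\mathcal I)$ is
smaller than an absolute constant, then
$\E[\rho(1-\rho)]\les Cd\,\zz(\mathcal I)$, with $C$ absolute.
\end{lemma}

\begin{proof}
We say that two blocks \emph{disagree} if exactly one of them is disordered. Suppose first
that $x$ and $y$ differ in one coordinate, and consider a two-dimensional coordinate torus
through them. In this torus, mark the dual edges which separate adjacent disagreeing blocks.
Adjacent blocks share a facet, so $\mathcal I$ occurs in one of the two blocks beside each
marked edge.

The marked edges form a union of edge-disjoint circuits. If $B_x$ and $B_y$ disagree, then a
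fixed path from $x$ to $y$ crosses one of these circuits an odd number of times. Let
$\ell\gre4$ be the length of that circuit. If $\ell<L$, the circuit is contractible and
encloses $x$ or $y$, so it passes within distance $\ell$ of one of them. If $\ell\gre L$, it
has at most $L^2\les\ell^2$ possible starting points. In both cases, there are at most
$C\ell^23^\ell$ possible circuits. There are $2^\ell$ ways to choose a block beside each edge,
and each choice involves at least $\ell/4$ distinct blocks. By \eqref{chessboard},
\begin{equation}
\Prob(B_x\text{ and }B_y\text{ disagree})
\les C\sum_{\ell\gre4}\ell^2\,6^\ell\,\zz(\mathcal I)^{\ell/4}\les C'\zz(\mathcal I)\,.
\end{equation}
Arbitrary $x$ and $y$ are joined by $d$ changes of one coordinate. The lemma follows by
averaging over $x$ and $y$.
\end{proof}

\section{First-order phase transition}\label{sec-main}

In this section we show that the derivative of $\psi$ jumps over the interval $(\eta,c)$. Let
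$r$ be the fraction of the blocks in which $\mathcal M$ occurs. The average of $v_p$ over
$\Pl$ is the average of its block averages. A block which is neither disordered nor of type
$\mathcal M$ contains a plaquette with $v_p>\delta$, so its block average exceeds
$\delta/M=2c$. Using \eqref{chi-v}, we get
\begin{equation}\label{sandwich}
2c\,(\rho-r)-\frac2N\ \les\ \bar u\ \les\ \xi+\rho+\frac2N\,.
\end{equation}
For large $N$, the event $\eta<\bar u<c$ therefore implies that
\begin{equation}
r>1/4\qquad\text{or}\qquad\eta/4\les\rho\les4/5\,.
\end{equation}
We have $\E[r]\les\zz(\mathcal M)$ by \eqref{chessboard}. Considering Proposition
\ref{suppressed}(i) and Lemma \ref{Peierls}, Markov's inequality shows that, for all
sufficiently large $N$ in our sequence,
\begin{equation}
\limsup_{L\to\infty}\ \Prob(\eta<\bar u<c)\les1/2\qquad\text{for all }\beta\in[0,\beta_+]\,.
\end{equation}
At a point of differentiability, $\bar u$ converges in probability to $\psi'(\beta)$. Hence
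\begin{equation}\label{gap}
\psi'(\beta)\notin(\eta,c)\qquad\text{whenever $\beta\in[0,\beta_+]$ and $\psi'(\beta)$ exists.}
\end{equation}
In addition, $\E[\rho]\les\zz(\mathcal D^c)$ and $\E[1-\rho]\les\zz(\mathcal D)$. Taking
expectations in \eqref{sandwich}, and using Proposition \ref{suppressed}, we get, for large $N$,
\begin{equation}\label{ends}
\psi'_-(\beta_-)\les\eta\,,\qquad\psi'_+(\beta_+)\gre c\,.
\end{equation}

The function $\psi'_-$ is nondecreasing and left continuous. By \eqref{ends}, there is a largest
$\beta_c\in[\beta_-,\beta_+]$ with $\psi'_-(\beta_c)\les\eta$. If $\beta_c=\beta_+$, then
$\psi'_+(\beta_c)\gre c$ by \eqref{ends}. Otherwise, $\psi'>\eta$ at all points of
differentiability in $(\beta_c,\beta_+]$, and thus $\psi'\gre c$ there by \eqref{gap}. These
points accumulate at $\beta_c$, so again $\psi'_+(\beta_c)\gre c$.

It remains to remove the choice of the sequence. By \eqref{c}, the constant $c$ depends only on
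$d$. Fix $\eta\in(0,c)$, and suppose that there were groups with $N\to\infty$, and perturbations
with $\sup|w_N|\to0$, for none of which such a point $\beta_c\in[1/d,1)$ exists. After passing
to a subsequence satisfying \eqref{subsequence}, the above argument would produce $\beta_c$ for
all large $N$, which is a contradiction. We conclude:

\begin{theorem}\label{main}
For every $d\gre3$ there is $c>0$ with the following property. For each $\eta\in(0,c)$, there
exist $N_0$ and $\varepsilon>0$ such that, if $G$ is $\mathrm U(N)$, $\mathrm{SU}(N)$,
$\mathrm{SO}(N)$ or $\mathrm{Sp}(N)$ with $N\gre N_0$, and $w$ is a perturbation with
$\sup|w|\les\varepsilon$, then the lattice gauge theory \eqref{model} has a first-order phase
transition at some $\beta_c\in[1/d,1)$, with
\begin{equation}
\psi'_-(\beta_c)\les\eta<c\les\psi'_+(\beta_c)\,.
\end{equation}
\end{theorem}

For $w=0$, the free energy depends only on the Lie algebra of $G$. Thus, in each dimension
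$d\gre3$, the adjoint Wilson action has a first-order transition for all but finitely many
compact simple Lie groups. The choice $w(g)=b\re\tr g$ gives the mixed action
$\beta\chi(U_p)+Nb\re\Tr U_p$ of \cite{BC}, which therefore has a first-order transition in
$\beta$ for every $|b|\les\varepsilon$ and $N\gre N_0$. The condition $d\gre3$ cannot be
weakened: for $d=2$ the plaquettes are independent up to boundary terms, and $\psi$ is analytic.

\end{document}
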